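\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title[Calabi--Yau varieties with isotrivial fibrations]{On the boundedness of Calabi--Yau varieties with isotrivial fibrations}
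\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that irreducible Calabi--Yau varieties of a given dimension which carry an isotrivial fibration are birationally bounded, with no assumption on the fiber. Consequently, constructions of Borcea--Voisin type produce only finitely many families of Calabi--Yau manifolds in each dimension, up to flops, whatever factors and groups are used.
\end{abstract}

\maketitle
\tableofcontents

All varieties are defined over $\C$.

\section{Introduction}

A \emph{$K$-trivial variety} is a normal projective variety $X$ with canonical singularities and $K_X\sim0$. It is an \emph{irreducible Calabi--Yau variety} if $n=\dim X\geq3$ and no quasi-\'etale cover of $X$ has a nonzero reflexive $p$-form with $0<p<n$. The smooth ones are called \emph{Calabi--Yau manifolds}. A fibration is \emph{isotrivial} if its general fibers are isomorphic to one another.

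Our main theorem is as follows.

\begin{thm}\label{main}
For every $n\geq 3$ there is an integer $N$ with the following property.

If $X$ is an $n$-dimensional irreducible Calabi--Yau variety and $f\colon X\to Z$ is an isotrivial fibration, then $f$ becomes generically trivial after a Galois base change of degree at most $N$. All such $X$ form a birationally bounded set, and the terminal ones are bounded in codimension $1$.
\end{thm}

The notions of boundedness are recalled in Section 2.2. Theorem \ref{main} settles the isotrivially fibered case of the following birational form of Yau's finiteness conjecture. We do not prove the conjecture in general.

\begin{conj}\label{yau}
Irreducible Calabi--Yau varieties of a fixed dimension are birationally bounded.
\end{conj}

A standard way to construct Calabi--Yau manifolds is to resolve a finite quotient of a product, as in the work of Borcea \cite{Bor97}, Voisin \cite{Voi93}, and Cynk and Hulek \cite{CH07}. In higher dimension the possible factors are not known to be bounded. Nevertheless this construction cannot contradict Conjecture \ref{yau}.

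\begin{cor}\label{BV}
Fix $n\geq3$. Consider the $n$-dimensional irreducible Calabi--Yau varieties birational to some $(F_1\times F_2)/G$, where $F_1,F_2$ are projective varieties of positive dimension, $G\subset\Aut(F_1)\times\Aut(F_2)$ is finite, and
\begin{itemize}
\item $F_1$ and $F_2$ are $K$-trivial, or
\item $G$ is abelian.
\end{itemize}
These varieties are birationally bounded.
\end{cor}

Most progress on Conjecture \ref{yau} concerns fibered varieties. Elliptic threefolds were treated by Gross \cite{Gro94} and by Filipazzi, Hacon and Svaldi \cite{FHS25}. For elliptic fibrations in higher dimension, see Birkar, Di Cerbo and Svaldi \cite{BDCS24} and Filipazzi and Xu \cite{FX26}. The closest result to ours is due to Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS25}. They prove birational boundedness when the fibers are abelian varieties, or primitive symplectic varieties of a fixed deformation type. Their fibrations need not be isotrivial, and they cover all fibered threefolds.

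In each of these works the type of the fiber is prescribed. Theorem \ref{main} also allows Calabi--Yau fibers of dimension at least $3$, symplectic fibers of unknown type, and quotients of products of these. The boundedness of the fiber is part of what has to be proved. It comes from the next result, in which no bound on the group is assumed.

\begin{thm}\label{quot}
For every $d$ there is an integer $N$ with the following property.

Let $F$ be a $d$-dimensional $K$-trivial variety with $H^1(F,\cO_F)=0$, and let $G\subset\Bir(F)$ be a finite group such that $F/G$ is rationally connected. Then $|G|\leq N$, and all such $F$ form a birationally bounded set. When $F$ is an irreducible Calabi--Yau variety, it is enough to assume that $F/G$ is uniruled.
\end{thm}

If $G$ acts faithfully on $H^0(F,K_F)$, this is a direct consequence of Birkar's theorem on rationally connected Calabi--Yau pairs \cite{Bir23b}, on which all our results depend. For the fibers we obtain a bound which does not involve the dimension of the total space.

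\begin{cor}\label{fibers}
Fix $d$. Consider the $d$-dimensional varieties $F$ with $H^1(F,\cO_F)=0$ which are the general fiber of an isotrivial fibration of some irreducible Calabi--Yau variety, of any dimension. These $F$ are bounded in codimension $1$.
\end{cor}

Isotrivial fibrations and automorphisms usually disappear under deformation. However, a single special member bounds a whole family. A typical special member is the Fermat, or Gepner, point in the family of quintic threefolds.

\begin{thm}\label{deform}
Fix $n\geq3$. Consider smooth projective families of $n$-dimensional Calabi--Yau manifolds over irreducible varieties, in which at least one fiber is birational to a variety as in Theorem \ref{main}, Corollary \ref{BV} or Theorem \ref{quot}. The set of all fibers of all such families is bounded in codimension $1$, and only finitely many Hodge diamonds occur in it.
\end{thm}

For $n\leq4$, bounds on Betti numbers with no such hypothesis have been announced by Xu \cite{Xu26}.

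\medskip

\noindent\textbf{Sketch of the proof.} An isotrivial fibration $X\to Z$ with fiber $F$ is birational to $(F\times C)/G\to C/G$ for a finite group $G$; see Koll\'ar \cite{Kol15}. Thus $X$ is birational to a cover of $F/G\times Z$ of degree $|G|$. Both factors are rationally connected, by an argument of Koll\'ar and Larsen \cite{KL09}. Both also carry klt Calabi--Yau boundaries which contain the branch divisors. For $Z$ this rests on the uniqueness of an lc place, used as in \cite[Theorem 3.3]{Jia24}. Birkar's theorem bounds the two pairs, and the problem is to bound $|G|$.

In Section 3 we lift $G$ to a Beauville--Bogomolov cover of $F$. We show that every non-abelian factor of this cover has a rationally connected cyclic quotient. This bounds the factor, and then its finite groups of automorphisms. So $G$ is bounded up to a subgroup of translations.

The translations need not be bounded for a given presentation of $X$. In Section 4 we use the vanishing of $2$-forms on $X$ to change the presentation so that they are. This step is an isotrivial counterpart of the finiteness of Tate--Shafarevich groups in \cite{Gro94,EFGMS25}.

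\section{Preliminaries}

\subsection{Notation and basic definitions}
We follow \cite{KM98} for singularities of pairs, except that $A(E;X,B)$ denotes the \emph{log} discrepancy of a divisor $E$ over $X$. A \emph{klt Calabi--Yau pair} is a projective klt pair $(X,B)$ with $K_X+B\sim_\Q0$.

A \emph{fibration} is a surjective morphism $X\to Z$ of normal projective varieties with connected fibers and $0<\dim Z<\dim X$. It is \emph{generically trivial} if it is a product over a dense open subset of $Z$. A \emph{cover} is a finite surjective morphism of normal varieties. It is \emph{quasi-\'etale} if it is \'etale in codimension $1$, and in that case it is \'etale over the smooth locus. A variety is called rationally connected if a smooth projective model of it is.

Let a finite group $G$ act faithfully on $X$. The \emph{inertia group} of a divisor $E$ over $X$ consists of the elements which fix $\ord_E$ and act trivially on its residue field. It is cyclic, its order is the ramification index of $E$ over $X/G$, and it fixes the center of $E$ pointwise.

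Let $V$ be a normal projective variety, and let $\widetilde V\to V$ be a resolution which is an isomorphism over $V_\reg$. The exceptional prime divisors are numerically independent by the negativity lemma. The homology sequence of $(\widetilde V,V_\reg)$ therefore shows that
\begin{equation}\label{H1}
H_1(V_\reg,\Z)\longrightarrow H_1(\widetilde V,\Z)\quad\text{is surjective with finite kernel.}
\end{equation}

\subsection{Boundedness}
A set of normal projective varieties is \emph{bounded} if its members are fibers of one projective morphism between schemes of finite type. It is \emph{birationally bounded}, respectively \emph{bounded in codimension $1$}, if each member is birational, respectively isomorphic in codimension $1$, to a member of a bounded set. A set of pairs is \emph{log bounded in codimension $1$} if, in addition, the supports of the boundaries have bounded degree on the bounded models.

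\begin{thm}[Birkar, Hacon--McKernan--Xu]\label{RC}
Fix $d$ and a DCC set $\Phi\subset[0,1)\cap\Q$. Consider the klt Calabi--Yau pairs $(V,\Delta)$ of dimension at most $d$, with coefficients in $\Phi$ and with $V$ rationally connected. Their coefficients lie in a finite set, and the pairs are log bounded in codimension $1$.
\end{thm}

\begin{proof}
The first claim is \cite[Theorem 1.5]{HMX14}. By \cite[Lemma 2.48]{Bir19} the pairs are $\epsilon$-lc for a fixed $\epsilon>0$. By \cite[Theorem 1.6]{Bir23b}, rationally connected varieties underlying $\epsilon$-lc Calabi--Yau pairs of fixed dimension are bounded in codimension $1$. On a bounded model, $\Delta$ has the same degree as $-K_V$. Its nonzero coefficients are bounded below, so its support has bounded degree.
\end{proof}

\begin{lemma}\label{covers}
Let $(V,D)$ range over a set which is log bounded in codimension $1$. Consider the covers $V'\to V$ of degree at most $N$ whose branch divisor lies in $\Supp D$.
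\begin{enumerate}
\item Only finitely many groups occur as $H_1(V'_\reg,\Z)$ or $H^2(V'_\reg,\Z)$.
\item The varieties $V'$ are birationally bounded.
\item The $K$-trivial ones are bounded in codimension $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing a closed subset of codimension at least $2$ from a smooth variety changes neither $H_1$ nor $H^2$. So we may replace $V$ by its bounded model, and $V'$ by the normalization of that model in $\C(V')$. We may take $D$ reduced. Put $d=\dim V$.

(1) Let $V^\circ=V_\reg\setminus\operatorname{Sing}D$. By generic topological triviality \cite{Ver76}, the pairs $(V^\circ,D\cap V^\circ)$ have finitely many homeomorphism types. The preimage of $V^\circ$ in $V'$ is smooth. Its topology is determined by a subgroup of index at most $N$ in the finitely generated group $\pi_1(V^\circ\setminus D)$. There are finitely many such subgroups.

(2) Compose with a finite linear projection $V\to\mathbb P^d$. The degree of $V'\to\mathbb P^d$ and the degree $c$ of its branch divisor are bounded. Let $L$ denote the pullback of a hyperplane, both on $V'$ and on a resolution $W$. By Nadel vanishing, $|K_W+(2d+1)L|$ defines a birational map. By the Hurwitz formula, $(c-d-1)L-K_{V'}$ is linearly equivalent to an effective divisor. Hence
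\[
\vol(K_W+(2d+1)L)\leq(c+d)^dL^d,
\]
and $V'$ is birational to a projective variety of bounded degree.

(3) The divisor $L$ is ample and free, and $H^i(V',jL)=0$ for $i,j>0$. By Castelnuovo--Mumford regularity, $(d+2)L$ is very ample. Its degree is bounded.
\end{proof}

\begin{lemma}\label{aut}
Let $Y$ range over a set of $K$-trivial varieties with $H^1(Y,\cO_Y)=0$ which is bounded in codimension $1$. Then the finite subgroups of $\Aut(Y)$ have bounded order.
\end{lemma}

\begin{proof}
Let $Y'$ be a bounded model of $Y$, with a very ample divisor $H$ of bounded degree. A resolution of $Y$ has irregularity $0$, so $\operatorname{Cl}(Y')=\operatorname{Cl}(Y)$ injects into $H^2(Y_\reg,\Z)$. By Lemma \ref{covers}(1) and Minkowski's bound, a finite subgroup of $\Aut(Y)$ has a subgroup of bounded index acting trivially on $H^2(Y_\reg,\Z)$.

This subgroup fixes the class of $H$. It therefore acts by projective transformations on $Y'$, embedded by $|H|$. The projective stabilizer of $Y'$ is a linear algebraic group acting faithfully on a non-uniruled variety, so it is finite. These stabilizers are fibers of one morphism of finite type, and thus have bounded order.
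\end{proof}

\begin{lemma}\label{terminal}
A birationally bounded set of terminal $K$-trivial varieties is bounded in codimension $1$. Its smooth members have finitely many Hodge diamonds.
\end{lemma}

\begin{proof}
After resolving and stratifying, we may assume that the members are birational to fibers of a smooth projective morphism $\mathcal W\to S$, with $S$ smooth, affine and irreducible. One fiber has a good minimal model of Kodaira dimension $0$. Hence $\mathcal W$ has a good minimal model over $S$ by \cite[Theorem 1.2]{HMX18}, and all fibers have Kodaira dimension $0$ by invariance of plurigenera.

Over a dense open subset of $S$, the fibers of this model are terminal, have torsion canonical class, and are birational to the fibers of $\mathcal W$. Birational terminal varieties with nef canonical class are isomorphic in codimension $1$ \cite[Corollary 3.54]{KM98}. Noetherian induction gives the first claim.

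A smooth member has the same stringy $E$-function as its bounded model \cite{Bat98}, and this function determines its Hodge numbers. After stratification the bounded models have simultaneous log resolutions, so only finitely many such functions occur.
\end{proof}

\subsection{\texorpdfstring{$K$}{K}-trivial varieties and their quotients}
Stability means slope stability with respect to every polarization. We use the singular Beauville--Bogomolov decomposition in the following form.

\begin{thm}[\cite{GKP16,Dru18,GGK19,HP19}]\label{BB}
Every $K$-trivial variety has a quasi-\'etale cover $Y_0\times Y_1\times\dots\times Y_k$, where
\begin{itemize}
\item $Y_0$ is an abelian variety, possibly a point, and
\item for $i\geq1$, $Y_i$ is $K$-trivial of dimension at least $2$, and every quasi-\'etale cover of $Y_i$ has stable tangent sheaf and $H^1(\cO)=0$.
\end{itemize}
Moreover, an irreducible Calabi--Yau variety has stable tangent sheaf.
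\end{thm}

The next two lemmas are essentially contained in \cite{KL09}.

\begin{lemma}\label{KL}
Let $X$ be $K$-trivial with stable tangent sheaf, and let $X\dashrightarrow R$ be dominant. If $\dim R<\dim X$, or if $R$ is uniruled, then $R$ is rationally connected.
\end{lemma}

\begin{proof}
Let $R'$ be a smooth projective model of the base of the maximal rationally connected fibration of $R$. In both cases $\dim R'<\dim X$. Suppose that $\dim R'>0$. Then $R'$ is not uniruled \cite{GHS03}, so $K_{R'}$ is pseudo-effective \cite{BDPP13}. The pullback of $\Omega^1_{R'}$ generates a subsheaf of $\Omega^{[1]}_X$ of rank $\dim R'$ and nonnegative degree. This contradicts stability.
\end{proof}

Let $F$ be $K$-trivial and let $G\subset\Aut(F)$ be finite. The \emph{quotient pair} $(V,\Delta)$ is given by $V=F/G$ and $\Delta=\sum(1-\frac1{m_j})D_j$, where $m_j$ is the ramification index over the prime divisor $D_j$. It is a klt Calabi--Yau pair. If a divisor $E'$ over $F$ has inertia group $J$ and lies above the divisor $E$ over $V$, then
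\begin{equation}\label{ram}
A(E';F)=|J|\cdot A(E;V,\Delta).
\end{equation}

\begin{lemma}\label{cyclic}
If $V=F/G$ is not uniruled, then $\Delta=0$ and $V$ is canonical. If $V$ is uniruled, then $F/J$ is uniruled for some cyclic subgroup $J\subset G$.
\end{lemma}

\begin{proof}
If all log discrepancies of $(V,\Delta)$ are at least $1$, then $\Delta=0$ and $V$ is canonical with $K_V\sim_\Q0$. So $V$ is not uniruled.

Suppose instead that $A(E;V,\Delta)<1$ for some $E$. By \cite[Corollary 1.4.3]{BCHM10} there is a $\Q$-factorial crepant model $(V',\Delta')$ on which $E$ is a divisor and $\Delta'\geq0$. Then $K_{V'}\equiv-\Delta'$ with $\Delta'\neq0$, so $V$ is uniruled \cite{MM86}. Let $J$ be the inertia group of a divisor above $E$. By \eqref{ram}, the quotient pair of $F$ by $J$ also has a log discrepancy less than $1$. Hence $F/J$ is uniruled as well.
\end{proof}

\subsection{Examples}
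The assumptions on $1$-forms and $2$-forms in our theorems are necessary.

\begin{exa}
Let $E$ be an elliptic curve and $G=E[m]\rtimes\{\pm1\}$. Then $E/G\cong\mathbb P^1$ and $|G|=2m^2$. So Theorem \ref{quot} fails without $H^1(F,\cO_F)=0$.
\end{exa}

\begin{exa}
Let $S\to\mathbb P^1$ be an isotrivial elliptic K3 surface with a section. Its Tate--Shafarevich group is $(\Q/\Z)^{22-\rho(S)}$. An element of order $m$ defines a projective K3 surface with an isotrivial genus one fibration, all of whose multisections have degree divisible by $m$. No base change of degree less than $m$ makes this fibration generically trivial. So Theorem \ref{main} does not extend to $n=2$.
\end{exa}

\section{Group actions with rationally connected quotient}

The goal of this section is the following proposition.

\begin{prop}\label{group}
For every $d$ there is an integer $N$ with the following property.

Let $F$ be a $d$-dimensional $K$-trivial variety, and let $G\subset\Aut(F)$ be a finite group with $F/G$ rationally connected. Then there are an abelian variety $A\subset\Aut(F)$ normalized by $G$, an abelian variety $A'\supset A$, a morphism $\nu\colon F\to A'$, and an integer $1\leq h\leq N$ such that
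\begin{itemize}
\item $[G:G\cap A]\leq N$, and
\item $\nu(t\cdot x)=\nu(x)+ht$ for all $t\in A$ and $x\in F$.
\end{itemize}
\end{prop}

We first make the decomposition theorem equivariant.

\begin{lemma}\label{split}
Let $F$ be $K$-trivial and let $G\subset\Aut(F)$ be finite. The cover $P=Y_0\times\dots\times Y_k\to F$ in Theorem \ref{BB} can be chosen to be Galois over $F/G$. Every automorphism of $P$ is a product of an automorphism of $Y_0$ and of isomorphisms $Y_i\to Y_{\sigma(i)}$, for a permutation $\sigma$ of $\{1,\dots,k\}$.
\end{lemma}

\begin{proof}
Start with any cover $P_0=\prod Y_i$ as in Theorem \ref{BB}. Let $P_1\to P_0$ be quasi-\'etale. The tangent bundle of $P_{1,\reg}$ splits as $\bigoplus\cE_i$ according to the factors, and $\cE_0$ is trivial. We claim that every $\gamma\in\Aut(P_1)$ preserves $\cE_0$ and permutes the other summands.

Fix $i\geq1$. Let $L$ be a connected component of the preimage of $Y_{i,\reg}\times\{y\}$, where $y$ is a general point of the product of the other factors. Then $L$ is an open subset, with complement of codimension at least $2$, of a quasi-\'etale cover of $Y_i$. The tangent bundle of $P_{1,\reg}$ restricts to $T_L\oplus\cO_L^{r}$. By stability,
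\[
\operatorname{End}(T_L)=\C,\qquad \operatorname{Hom}(T_L,\cO_L)=\operatorname{Hom}(\cO_L,T_L)=0.
\]
So the projectors of the splitting $\bigoplus\gamma^*\cE_j$ are block diagonal along $L$, and exactly one of them is nonzero on $T_L$. Call its index $j(i)$. Then
\[
\cE_i\subset\gamma^*\cE_{j(i)},\qquad \gamma^*\cE_j\subset\bigoplus_{l\neq i}\cE_l\quad\text{for }j\neq j(i).
\]
We have $j(i)\neq0$, because $\gamma^*\cE_0$ is trivial. Applying the same argument to $\gamma^{-1}$ shows that the first inclusion is an equality. The second inclusion, taken for all $i\geq1$, gives $\gamma^*\cE_0=\cE_0$. This proves the claim. For $P_1=P_0$ it also proves the last sentence of the lemma.

Now let $P_1$ be the Galois closure of $P_0\to F/G$. It is a compositum of quasi-\'etale covers of $F$, so it is quasi-\'etale over $P_0$. The group $K=\pi_1(P_{1,\reg})$ has finite index in $\prod\pi_1(Y_{i,\reg})$. Put $K_i=K\cap\pi_1(Y_{i,\reg})$ for $0\leq i\leq k$. This is a normal subgroup of $K$, and it is the image of the fundamental group of a general leaf of $\cE_i$.

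By the claim, the finite index subgroup $\prod K_i\subset K$ is preserved by every automorphism of $P_1$. Let $P\to P_1$ be the corresponding Galois cover. Every automorphism of $P_1$ lifts to $P$, so $P$ is Galois over $F/G$. It is a product of quasi-\'etale covers of the $Y_i$, as required.
\end{proof}

\begin{lemma}\label{factor}
Fix $d$. Let $Y$ be a $K$-trivial variety of dimension at most $d$, with stable tangent sheaf and $H^1(Y,\cO_Y)=0$. If $\Gamma\subset\Aut(Y)$ is finite and $Y/\Gamma$ is uniruled, then $|\Gamma|$ is bounded in terms of $d$.
\end{lemma}

\begin{proof}
By Lemmas \ref{cyclic} and \ref{KL}, there is a cyclic subgroup $J\subset\Gamma$ such that $V=Y/J$ is rationally connected. By Theorem \ref{RC}, the quotient pair $(V,\Delta)$ is log bounded in codimension $1$, and the indices $m_j$ are bounded.

Let $J_1\subset J$ be generated by the inertia groups of the prime divisors on $Y$. Since $J$ is cyclic, $|J_1|$ is the least common multiple of the $m_j$, and so it is bounded. The cover $Y/J_1\to V$ is quasi-\'etale, so $J/J_1$ is a quotient of $H_1(V_\reg,\Z)$. This group is finite by \eqref{H1}, because a resolution of $V$ is simply connected. Its order is bounded by Lemma \ref{covers}(1).

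Thus $|J|$ is bounded. By Lemma \ref{covers}(3), $Y$ is bounded in codimension $1$. Now apply Lemma \ref{aut}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
Take $P=Y_0\times\dots\times Y_k$ as in Lemma \ref{split}. Let $\Gamma$ and $H$ be the Galois groups of $P$ over $F/G$ and over $F$, so that $G=\Gamma/H$. Let $\Theta\subset\Gamma$ be the normal subgroup of elements which act on $Y_0$ by translations and trivially on $Y_1\times\dots\times Y_k$. After dividing $P$ by $H\cap\Theta$, we may assume that $H\cap\Theta=1$.

Fix $i\geq1$. Let $\Gamma_i\subset\Aut(Y_i)$ be the group induced by the stabilizer of the index $i$, and put $W=Y_i/\Gamma_i$. We claim that $W$ is uniruled. Suppose that the orbit of $i$ has $s$ elements, and identify the corresponding factors with $Y_i$ by elements of $\Gamma$. The resulting surjection $P\to\operatorname{Sym}^sW$ is $\Gamma$-invariant. Since $P/\Gamma=F/G$, the variety $\operatorname{Sym}^sW$ is rationally connected.

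If $W$ is not uniruled, then a resolution $\widetilde W$ has a nonzero pluricanonical form $\sigma$, by Lemma \ref{cyclic}. Since $\dim W\geq2$, the cover $\widetilde W^s\to\operatorname{Sym}^s\widetilde W$ is quasi-\'etale, and its target is canonical by the Reid--Tai criterion; see \cite{AA03}. So the square of $\sigma\boxtimes\dots\boxtimes\sigma$ gives a nonzero pluricanonical form on a resolution of $\operatorname{Sym}^sW$. This is a contradiction, and the claim follows.

By Lemma \ref{factor}, each $|\Gamma_i|$ is bounded. The image of $\Gamma$ in $\operatorname{GL}(H_1(Y_0,\Z))$ has bounded order by Minkowski's theorem, and $k\leq d$. Hence $[\Gamma:\Theta]$ is bounded, and so is $h:=|H|$.

Let $Y_0^H\subset Y_0$ be the subgroup fixed by the linear parts of all elements of $H$, and let $A$ be its identity component. Translations by $A$ commute with $H$, so $A$ acts on $F$. The action is faithful because $H\cap\Theta=1$. It is normalized by $G$ because $H$ is normal in $\Gamma$.

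Commutators of elements of $H$ and $\Theta$ lie in $H\cap\Theta=1$, so $\Theta\subset Y_0^H$. The sum of the linear parts of the elements of $H$ maps $Y_0$ into $A$, and it is multiplication by $h$ on $Y_0^H$. Therefore $h\Theta\subset A$. The group $\Theta$ is generated by at most $2d$ elements, so $[\Theta:\Theta\cap A]\leq h^{2d}$. It follows that $[G:G\cap A]$ is bounded.

Finally put $A'=Y_0$. The morphism $P\to Y_0$ sending $(y_0,\dots,y_k)$ to $\sum_{\gamma\in H}\gamma(y_0)$ is $H$-invariant. It descends to the required morphism $\nu$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{quot}]
Replace $F$ by a $\Q$-factorial terminalization. Then $G$ acts by isomorphisms in codimension $1$. Let $H$ be an effective ample divisor and put $D=\sum_{g\in G}g_*H$. The section ring of $D$ is finitely generated, by \cite{BCHM10} applied to $(F,\epsilon D)$. Its Proj is a $K$-trivial variety birational to $F$ on which $G$ acts regularly. So we may assume that $G\subset\Aut(F)$.

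Apply Proposition \ref{group}. Since $H^1(F,\cO_F)=0$, the morphism $\nu$ is constant. Hence $A=0$ and $|G|$ is bounded. By Theorem \ref{RC} and Lemma \ref{covers}(3), this model of $F$ is bounded in codimension $1$. The last sentence of the theorem follows from Lemma \ref{KL}.
\end{proof}

The following description of isotrivial fibrations is well known; compare \cite{Kol15}.

\begin{lemma}\label{present}
Let $X$ be $K$-trivial, and let $f\colon X\to Z$ be an isotrivial fibration with general fiber $F$. There are a finite group $G\subset\Aut(F)$ and a Galois cover $C\to Z$ with group $G$ such that $X$ and $(F\times C)/G$ are isomorphic over a dense open subset of $Z$.
\end{lemma}

\begin{proof}
The fiber $F$ is $K$-trivial; let $d$ be its dimension. It is not uniruled, so $\Aut^0(F)$ is an abelian variety and $\Aut(F,L_F)$ is finite for every ample line bundle $L_F$. By \cite[Proposition 6.9]{GKP16} and Serre duality,
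\[
h^0(T_F)=h^0(\Omega_F^{[d-1]})=h^{d-1}(\cO_F)=h^1(\cO_F).
\]
Hence the map $\Aut^0(F)\to\Pic^0(F)$, $a\mapsto a^*L_F\otimes L_F^{-1}$, is surjective.

Let $L$ be ample on $X$. Let $U\subset Z$ be a smooth dense open subset over which $f$ is flat with all closed fibers isomorphic to $F$. The scheme $\operatorname{Isom}_U(F\times U,X_U)$ has countably many irreducible components, so one of them dominates $U$. Along this component the pullbacks of $L$ to $F$ are algebraically equivalent to a fixed $L_F$. By the first paragraph, $(X_z,L|_{X_z})\cong(F,L_F)$ for general $z$.

After shrinking $U$, these polarized isomorphisms form a torsor over $U$ under the finite group $\Aut(F,L_F)$. Take a connected component, let $G$ be its stabilizer, and let $C$ be the normalization of $Z$ in its function field.
\end{proof}

We prove Theorem \ref{main} under hypotheses which are birationally invariant.

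\begin{thm}\label{general}
Fix $n$. Let $X$ be an $n$-dimensional $K$-trivial variety such that
\begin{itemize}
\item[(a)] a resolution of $X$ has no nonzero holomorphic $2$-form, and
\item[(b)] every variety of dimension less than $n$ which is rationally dominated by $X$ is rationally connected.
\end{itemize}
Let $f\colon X\to Z$ be an isotrivial fibration. Then $G$ in Lemma \ref{present} can be chosen of order bounded in terms of $n$, and all such $X$ form a birationally bounded set.
\end{thm}

\begin{proof}
Begin with any $F,G,C$ as in Lemma \ref{present}. By (b), both $Z$ and $F/G$ are rationally connected. In this proof, all bounds depend only on $n$.

\medskip
\emph{Step 1. We construct a boundary on $Z$ which contains the branch divisor of $C\to Z$.}

A generator of $H^0(X,K_X)$ pulls back to $\omega_F\wedge\eta$, where $\omega_F$ generates $H^0(F,K_F)$ and $\eta$ is a rational top form on $C$. Since $X$ is canonical, $\eta$ is holomorphic on every smooth projective model of $C$. The group $G$ acts on $\eta$ by a character, so $\eta^{\otimes|G|}$ descends to a rational pluricanonical form $\eta_Z$ on $Z$.

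Put $B=-\frac1{|G|}\operatorname{div}(\eta_Z)$, so that $K_Z+B\sim_\Q0$. Let $Q$ be a divisor over $Z$, and let $Q'$ be a divisor over $C$ lying above it. Let $I\subset G$ be the inertia group of $Q'$, and put $m=|I|$ and $a=1+\ord_{Q'}\eta$. Then
\begin{equation}\label{am}
A(Q;Z,B)=a/m>0.
\end{equation}

Now let $Q$ be a prime divisor on $Z$. Work over a small neighborhood of its generic point, where $Q=\operatorname{div}(z)$, and let $\widetilde Q\subset C$ be its reduced preimage. Let $E$ be a divisor over $X$, and let $E'$ be a divisor over $F\times C$ lying above it, with ramification index $e$. Comparing the orders of the volume form and of $z$ gives
\[
e\cdot A(E;X,tf^*Q)=A\bigl(E';F\times C,(1-a+tm)F\times\widetilde Q\bigr).
\]
The pair $(F\times C,F\times\widetilde Q)$ is plt, since $F$ is canonical. So the lc threshold of $f^*Q$ is $a/m$. Moreover, $(X,\frac amf^*Q)$ has exactly one lc place, namely the divisor $E_Q$ below $F\times Q'$. As $G$ acts faithfully on $F$, the divisor $F\times Q'$ has trivial inertia group. Thus $\ord_{E_Q}z=m$.

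Let $D$ be a component of $f^*Q$ dominating $Q$, and let $\mu$ be its multiplicity. Then
\begin{equation}\label{mult}
\mu\cdot a/m\leq1.
\end{equation}
In particular $B\geq0$, and $(Z,B)$ is a klt Calabi--Yau pair by \eqref{am}. If $Q\not\subset\Supp B$, then $a/m=1$. In this case $\mu=1$ and $D$ is an lc place. Hence $D=E_Q$ and $m=1$. So $C\to Z$ is \'etale over
\[
U:=Z_\reg\setminus\Supp B.
\]

By the ACC for lc thresholds \cite[Theorem 1.1]{HMX14}, the coefficients $1-a/m$ of $B$ lie in a DCC set depending only on $n$. By Theorem \ref{RC} they lie in a finite set, and $(Z,B)$ is log bounded in codimension $1$. By \eqref{mult}, the multiplicities $\mu$ are bounded.

\medskip
\emph{Step 2. We control the ramification of the translation part of $G$.}

Let $A,\nu,h$ be given by Proposition \ref{group}. Put $T=G\cap A$, $\overline G=G/T$ and $C_0=C/T$. The order of $\overline G$ is bounded, and $\overline G$ acts on $A$ by conjugation.

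Keep $Q\subset Z$, $Q'$, $I$ and $D$ as in Step 1. Choose a divisor $D'$ over $F\times C$ above $D$ whose valuation restricts to $l\cdot\ord_{Q'}$ on $\C(C)$, for some integer $l\geq1$. Its inertia group $J$ is contained in $I$, and
\[
|J|\mu=\ord_{D'}z=lm.
\]
So $[I:J]\leq\mu$. The group $J$ fixes the center of $D'$ pointwise, and hence has a fixed point on $F$. The equivariance of $\nu$ shows that the cyclic group $J\cap T$ is killed by $h$. We conclude that
\begin{equation}\label{IT}
|I\cap T|\leq\mu h.
\end{equation}

Let $\widetilde U\to U$ be the universal cover and $\Pi$ its deck group. Let $\rho\colon\Pi\to G$ be the homomorphism defining $C$. The subgroup $\Pi_0=\rho^{-1}(T)$ is the fundamental group of the preimage $C_0^\circ\subset C_0$ of $U$. The restriction of $\rho$ gives a $\overline G$-equivariant homomorphism
\[
\chi\colon H_1(C_0^\circ,\Z)\longrightarrow T.
\]
Let $\widetilde C_0$ be an equivariant resolution of $C_0$. Using \eqref{H1}, put
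\[
M=H_1(\widetilde C_0,\Z)/\text{torsion}=H_1(C_{0,\reg},\Z)/\text{torsion}.
\]
The kernel of the surjection $H_1(C_0^\circ,\Z)\to H_1(C_{0,\reg},\Z)$ is generated by loops around prime divisors of $C_0$. Their images under $\chi$ have bounded order by \eqref{IT}. The torsion of $H_1(C_{0,\reg},\Z)$ is bounded by Lemma \ref{covers}(1). Hence $e_1\chi$ factors through $M$ for a bounded integer $e_1\geq1$.

\medskip
\emph{Step 3. Up to bounded torsion, $\chi$ is induced by a morphism of Hodge structures.}

Put $\Lambda=H_1(A,\Z)$, so that $T\subset\Lambda_\Q/\Lambda$. Since $M$ is free, $e_1\chi$ lifts to a homomorphism $\varphi\colon M\to\Lambda_\Q$. Define
\[
e_2=e_1|\overline G|,\qquad \psi=\frac1{e_2}\sum_{g\in\overline G}g\circ\varphi\circ g^{-1}.
\]
Then $e_2$ is bounded and $\psi$ is $\overline G$-equivariant. Writing $[\gamma]\in M$ for the class of $\gamma\in\Pi_0$, we have
\begin{equation}\label{close}
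e_2\bigl(\rho(\gamma)-\psi([\gamma])\bigr)=0\quad\text{in }\Lambda_\Q/\Lambda.
\end{equation}

We claim that $\psi$ is a morphism of Hodge structures. A $\overline G$-invariant polarization of $A$ gives an isomorphism of Hodge structures
\[
\operatorname{Hom}_{\overline G}(M_\Q,\Lambda_\Q)\cong\bigl(H^1(A,\Q)\otimes H^1(\widetilde C_0,\Q)\bigr)^{\overline G}(1).
\]
So it is enough to show that $\bigl(H^{1,0}(A)\otimes H^{1,0}(\widetilde C_0)\bigr)^{\overline G}=0$.

Let $\widetilde F$ be an equivariant resolution of $F$. As $F$ has rational singularities, $H^1(F,\Q)=H^1(\widetilde F,\Q)$. The orbit maps $A\to F$ are homotopic to one another, so they induce a single $G$-equivariant map $H^{1,0}(\widetilde F)\to H^{1,0}(A)$. This map is surjective, because the composite of an orbit map with $\nu$ is finite. It has a $G$-equivariant section, and therefore
\[
\bigl(H^{1,0}(A)\otimes H^{1,0}(\widetilde C_0)\bigr)^{\overline G}\hookrightarrow H^{2,0}(\widetilde F\times\widetilde C_0)^G.
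\]
Invariant forms descend to holomorphic forms on a resolution of $(F\times C_0)/G$. This variety is rationally dominated by $X$, so the right-hand side vanishes by (a). The claim follows.

\medskip
\emph{Step 4. We change the presentation.}

By Step 3, $\psi$ extends to a complex linear map from the Lie algebra of $\operatorname{Alb}(\widetilde C_0)$ to that of $A$. Lift the Albanese map to a holomorphic map $\alpha$ from $\widetilde U$ to the former Lie algebra. For $\gamma\in\Pi$ with image $\overline\gamma\in\overline G$, we have
\[
\alpha(\gamma u)=\overline\gamma\,\alpha(u)+c(\gamma),
\]
where $c(\gamma)$ does not depend on $u$, and $c(\gamma)=[\gamma]$ for $\gamma\in\Pi_0$. Let $s\colon\widetilde U\to A$ and $\tau(\gamma)\in A$ be the reductions of $\psi\circ\alpha$ and $\psi(c(\gamma))$ modulo $\Lambda$. Then $s(\gamma u)=\overline\gamma\,s(u)+\tau(\gamma)$.

Over $U$, the variety $(F\times C)/G$ is the quotient of $F\times\widetilde U$ by the action $\gamma(x,u)=(\rho(\gamma)x,\gamma u)$. Conjugate this action by
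\[
\Psi(x,u)=\bigl((-s(u))\cdot x,\,u\bigr).
\]
The new action is $\gamma(x,u)=(\rho'(\gamma)x,\gamma u)$, where
\[
\rho'(\gamma)=(-\tau(\gamma))\circ\rho(\gamma)\in\Aut(F).
\]
In particular $\rho'$ is a homomorphism. By \eqref{close}, $\rho'(\Pi_0)\subset A[e_2]$. So $G':=\rho'(\Pi)$ is finite, of order at most $|\overline G|e_2^{2n}$.

Let $C'\to Z$ be the Galois cover defined by $\rho'$. It is \'etale over $U$. Since $\psi$ is rational, $s$ descends to a morphism on a finite \'etale cover of $\widetilde C_0$. Hence $\Psi$ induces an algebraic isomorphism between $(F\times C)/G$ and $(F\times C')/G'$ over $U$. This proves the first assertion.

\medskip
\emph{Step 5. We bound $X$.}

By (b), $V=F/G'$ is rationally connected. So the quotient pair $(V,\Delta)$ is log bounded in codimension $1$, by Theorem \ref{RC}. The cover
\[
(F\times C')/G'\longrightarrow V\times Z
\]
has degree $|G'|$, and its branch divisor lies in $(\Supp\Delta\times Z)\cup(V\times\Supp B)$. By Step 1 and Lemma \ref{covers}(2), $X$ is birationally bounded.
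\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An irreducible Calabi--Yau variety satisfies (a) because $n\geq3$. It satisfies (b) by Theorem \ref{BB} and Lemma \ref{KL}. Apply Theorem \ref{general} and Lemma \ref{terminal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BV}]
Let $X$ be such a variety, put $X'=(F_1\times F_2)/G$, and let $G_i$ be the image of $G$ in $\Aut(F_i)$.

Suppose that the $F_i$ are $K$-trivial. By Lemma \ref{cyclic}, $X'$ is canonical with $K_{X'}\sim_\Q0$. As $X'$ is birational to $X$, we have $K_{X'}\sim0$, and $X'$ satisfies (a) and (b). The morphism $X'\to F_2/G_2$ is an isotrivial fibration with general fiber $F_1/\ker(G\to G_2)$. So Theorem \ref{general} applies.

Suppose that $G$ is abelian. The group $(G_1\times G_2)/G$ acts birationally on $X$, with quotient $F_1/G_1\times F_2/G_2$. Each factor is rationally connected by Lemma \ref{KL}. So Theorem \ref{quot} applies.
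\end{proof}

\begin{proof}[Proof of Corollary \ref{fibers}]
By Lemmas \ref{present} and \ref{KL}, there is a finite group $G\subset\Aut(F)$ with $F/G$ rationally connected. Theorem \ref{quot} bounds $|G|$ in terms of $d$. Conclude by Theorem \ref{RC} and Lemma \ref{covers}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Let $X_0$ be the special fiber and $X_1$ any other fiber. Joining the two base points by a curve and normalizing, we may assume that the family is $\cX\to S$ with $S$ a smooth affine curve.

By the results above and Lemma \ref{terminal}, $X_0$ is isomorphic in codimension $1$ to a member of a bounded set. So it has a big divisor $H$ of bounded volume such that $|H|$ has no fixed component. The fibers have $h^1(\cO)=h^2(\cO)=0$, so the components of $\Pic_{\cX/S}$ are finite and \'etale over $S$. After a base change, $H$ extends to a line bundle $L$ on $\cX$. Let $H'$ be ample on $\cX$, and let $X_\eta$ denote the generic fiber.

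\medskip
\emph{Claim. If $s\geq0$ is rational and $M=L+sH'$ is big over $S$, then $\vol(M|_{X_\eta})=\vol(M|_{X_0})$.}
\medskip

We have $K_{\cX}\sim_S0$. Choose a klt boundary which is $\Q$-linearly equivalent over $S$ to $\epsilon M$, with $\epsilon>0$ small. By \cite[Corollary 1.4.2]{BCHM10} there is an $M$-MMP $\cX\dashrightarrow\cX'$ over $S$, at the end of which the transform $M'$ of $M$ is nef over $S$.

No fiber is contracted, since the fibers are irreducible and numerically trivial over $S$. Every step is crepant for the plt pairs $(\cX,X_t)$. By adjunction, the fibers of every intermediate model are $K$-trivial varieties birational to the original fibers. As $X_0$ is terminal, every prime divisor of an intermediate central fiber is already a divisor on $X_0$.

We show by induction that each step is an isomorphism at the generic point of every prime divisor $D$ of $X_0$. Suppose that this fails for the first time at some step. The central fiber before this step is isomorphic in codimension $1$ to $X_0$, and the transform of $D$ is covered by $M$-negative curves. So $D$ lies in the stable base locus of $M|_{X_0}=H+sH'|_{X_0}$. This contradicts the choice of $H$.

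Take a common resolution $p\colon W\to\cX$, $q\colon W\to\cX'$ which is an isomorphism over the locus where $\cX\dashrightarrow\cX'$ is one. Then $p^*M=q^*M'+E$, with $E$ effective and $q$-exceptional. By the two previous paragraphs, the restriction of $E$ to the normalized strict transform of $X_0$ is exceptional over $X_0'$. Hence
\[
\vol(M|_{X_0})=(M'|_{X'_0})^n=(M'|_{X'_\eta})^n=\vol(M|_{X_\eta}),
\]
which proves the claim.

\medskip
Let $s_0$ be the infimum of the numbers $s\geq0$ for which $L+sH'$ is big over $S$. By the claim, the volume of $L+sH'$ on $X_\eta$ is at least $\vol(H)>0$ for all rational $s>s_0$. By continuity $L+s_0H'$ is big over $S$. Bigness is an open condition, so $s_0=0$.

Now run the MMP above for $M=L$. The fiber $X_1'$ is normal and Cartier in $\cX'$, so $\cX'$ is smooth at its points of codimension $1$. Thus $M'|_{X_1'}$ is an integral divisor. It is nef, and its volume is $\vol(H)$.

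By \cite[Corollary 1.4]{Bir23a}, there is an integer $m$, depending only on $n$, such that the $m$-th multiple of any nef and big integral divisor on an $n$-dimensional $K$-trivial variety defines a birational map. So $X_1$ is birational to a projective variety of degree at most $m^n\vol(H)$. Lemma \ref{terminal} completes the proof.
\end{proof}

\begin{thebibliography}{EFGMS25}

\bibitem[AA03]{AA03} D.~Arapura and S.~Archava, \emph{Kodaira dimension of symmetric powers}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1369--1372.

\bibitem[Bat98]{Bat98} V.~Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, in: Integrable systems and algebraic geometry, World Scientific, 1998, 1--32.

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.

\bibitem[Bir23a]{Bir23a} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.

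\bibitem[Bir23b]{Bir23b} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BDCS24]{BDCS24} C.~Birkar, G.~Di Cerbo and R.~Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. \textbf{128} (2024).

\bibitem[Bor97]{Bor97} C.~Borcea, \emph{K3 surfaces with involution and mirror pairs of Calabi--Yau manifolds}, in: Mirror symmetry II, Amer. Math. Soc., 1997, 717--743.

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

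\bibitem[CH07]{CH07} S.~Cynk and K.~Hulek, \emph{Higher-dimensional modular Calabi--Yau manifolds}, Canad. Math. Bull. \textbf{50} (2007), 486--503.

\bibitem[Dru18]{Dru18} S.~Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. \textbf{211} (2018), 245--296.

\bibitem[EFGMS25]{EFGMS25} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi, \emph{Boundedness of some fibered $K$-trivial varieties}, arXiv:2507.00973.

\bibitem[FHS25]{FHS25} S.~Filipazzi, C.~Hacon and R.~Svaldi, \emph{Boundedness of elliptic Calabi--Yau threefolds}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem[FX26]{FX26} S.~Filipazzi and F.~Xu, \emph{On the boundedness of elliptic Calabi--Yau 4-folds}, arXiv:2607.27048.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

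\bibitem[GGK19]{GGK19} D.~Greb, H.~Guenancia and S.~Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. \textbf{23} (2019), 2051--2124.

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Singular spaces with trivial canonical class}, Adv. Stud. Pure Math. \textbf{70} (2016), 67--113.

\bibitem[Gro94]{Gro94} M.~Gross, \emph{A finiteness theorem for elliptic Calabi--Yau threefolds}, Duke Math. J. \textbf{74} (1994), 271--299.

\bibitem[HMX14]{HMX14} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HMX18]{HMX18} C.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018), 865--901.

\bibitem[HP19]{HP19} A.~H\"oring and T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019), 395--419.

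\bibitem[Jia24]{Jia24} J.~Jiao, \emph{On structures and discrepancies of klt Calabi--Yau pairs}, arXiv preprint, 2024.

\bibitem[Kol15]{Kol15} J.~Koll\'ar, \emph{Deformations of elliptic Calabi--Yau manifolds}, in: Recent advances in algebraic geometry, Cambridge Univ. Press, 2015, 254--290.

\bibitem[KL09]{KL09} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 179--211.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[MM86]{MM86} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem[Ver76]{Ver76} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

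\bibitem[Voi93]{Voi93} C.~Voisin, \emph{Miroirs et involutions sur les surfaces K3}, Ast\'erisque \textbf{218} (1993), 273--323.

\bibitem[Xu26]{Xu26} K.~Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\end{thebibliography}

\end{document}
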